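\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{dummy}{Dummy}[section]
\newtheorem{definition}[dummy]{Definition}
\newtheorem{lemma}[dummy]{Lemma}
\newtheorem{proposition}[dummy]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[dummy]{Remark}
\newenvironment{remark}{\begin{rem}}{\hfill$\Diamond$\end{rem}}

\newcommand\bC{\mathbb C}
\newcommand\bF{\mathbb F}
\newcommand\bQ{\mathbb Q}
\newcommand\bS{\mathbb S}
\newcommand\bZ{\mathbb Z}
\newcommand\cC{\mathcal C}
\newcommand\cL{\mathcal L}
\newcommand\cM{\mathcal M}
\newcommand\cT{\mathcal T}
\newcommand\cW{\mathcal W}
\newcommand\one{\mathbf 1}
\newcommand\id{\mathrm{id}}
\newcommand\ev{\mathrm{ev}}
\newcommand\coev{\mathrm{coev}}
\newcommand\Vect{\mathbf{Vec}}
\newcommand\SVec{\mathbf{SVec}}
\newcommand\Rep{\mathbf{Rep}}
\DeclareMathOperator\Hom{Hom}
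\DeclareMathOperator\End{End}
\DeclareMathOperator\Fun{Fun}
\DeclareMathOperator\Map{Map}
\DeclareMathOperator\Pic{Pic}
\DeclareMathOperator\pic{pic}
\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\Sq{Sq}
\DeclareMathOperator\tors{tors}
\DeclareMathOperator*\colim{colim}

\title{On the Morita classification of topological orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Johnson-Freyd proved that topological orders, i.e.\ multifusion $n$-categories with trivial centre, are Morita invertible. The resulting groups of gravitational anomalies were known up to $(4{+}1)$ dimensions. We identify them, in all higher dimensions, with the character groups of a bordism theory. It follows that outside $(2{+}1)$ dimensions every topological order has finite order: some stack of copies of it has a gapped boundary. The number of copies needed is bounded in each of these dimensions except the spacetime dimensions $9,14,19,\dots$, where every order occurs. We compute the groups away from the prime $2$. We also list the spacetime dimensions in which every topological order has a gapped boundary: they are $1,2$ for bosons and $2,4,5,6$ for fermions.
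\end{abstract}

\tableofcontents

\section{Introduction and summary of results}

A basic question about a topological order is whether it admits a gapped boundary. Building on proposals of Kong, Wen and their collaborators \cite{KW}, Johnson-Freyd \cite{JF} defines an $(n{+}1)$-dimensional topological order to be a multifusion $n$-category with trivial centre. His Theorem~2 says that these are exactly the Morita-invertible monoidal $n$-categories. Their Morita classes therefore form an abelian group under stacking. The class of a topological order is its gravitational anomaly, and it vanishes exactly when there is a gapped boundary. This article studies that group in all dimensions.

\begin{definition}
Let $\Sigma$ denote Karoubi-completed delooping. Set $V^d=\Sigma^d\bC$ and $sV^d=\Sigma^{d-1}\SVec$, and write
$$\cW^d=\Pic(V^d),\qquad s\cW^d=\Pic(sV^d)$$
for their groups of isomorphism classes of invertible objects.
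\end{definition}

By \cite[Theorem~2 and Remark~2.7]{JF}, these are the groups of Morita classes of bosonic and fermionic topological orders of spacetime dimension $d-1$. They were known for $d\le6$. The cases $d\le4$ are in \cite[\S5]{JF}, where also $\cW^1=0$ and $s\cW^1=\bZ_2$. For $d=4$ one finds the Witt groups $\cW$ and $s\cW$ of braided fusion categories. Davydov, Nikshych and Ostrik \cite{DNO} showed that $s\cW$ is the sum of a free abelian group of countably infinite rank and an infinite group of exponent~$4$. The case $d=5$ follows from \cite[\S5]{JF} and \cite{JFR}, and the case $d=6$ is due to Johnson-Freyd and Yu \cite{JFY}. In the table below, the entries to the right of the second bar are proved here. The symbol $\infty$ stands for an infinite group, and $A^\infty$ for a countably infinite direct sum.
$$
\begin{array}{c|ccccc|cccccc}
d&2&3&4&5&6&7&8&9&10&11&\ge12\\ \hline
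\cW^d&0&0&\cW&\bZ_2&\bZ_2^\infty&\infty&\infty&\infty&\infty&\infty&\infty\\
s\cW^d&\bZ_2&0&s\cW&0&0&0&\infty&\infty&\infty&\infty&\infty\\
\text{odd torsion}&0&0&0&0&0&0&\bZ_3&\bZ_3^\infty&(\bQ/\bZ)[\frac12]^\infty&\bZ_3&\text{Thm.~\ref{thm.odd}}
\end{array}
$$

Our first main result, Theorem~\ref{thm.bordism}, provides a profinite space $X$ with an oriented stable spherical fibration $X\to BSG$ such that
$$\cW^d\cong(\pi_dMX)^\vee\qquad\text{for all }d\ge6.$$
Here $MX$ is the Thom spectrum and $(-)^\vee$ is the Pontryagin dual. The theorem computes every homotopy group of the fibre of $X\to BSG$. For fermions, $X$ is replaced by its $3$-connected cover.

Our second main result, Theorem~\ref{thm.torsion}, strengthens Morita invertibility to finiteness of order. For $d\ge5$ the groups $\cW^d$ and $s\cW^d$ have finite exponent, except that for $d=10,15,20,\dots$ there is an additional summand $(\bQ/\bZ)^\infty$. Thus anomalies of infinite order occur only in $(2{+}1)$ dimensions. Theorem~\ref{thm.odd} computes the odd torsion in every degree in classical terms. Theorem~\ref{thm.list} decides, for every $d$, whether the groups are zero, finite or infinite. At the prime $2$ we do not determine the Postnikov invariants of $X\to BSG$, and so we do not obtain the isomorphism type of the $2$-primary part of finite exponent.

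Section~\ref{sec.boundary} develops a calculus of boundary conditions using only units and counits of adjunctions. Section~\ref{sec.galois} constructs $X$ as the classifying space of the absolute Galois group of the tower $V^\bullet$. Section~\ref{sec.surgery} simplifies boundary conditions by a form of surgery, whose only obstruction is a linking form in the middle dimension (Theorem~\ref{thm.surgery}). Section~\ref{sec.classification} deduces the results above.

\begin{remark}
We use the same foundations as \cite{JF}. The general facts about higher categories that we need are listed as (K1)--(K3) in \S\ref{subsec.towers}. Their proofs in \cite{GJF,JF,KZ1} are model-independent and assume the theory of colimits described in \cite{GJF}, and our results inherit this dependence. Reutter and Zetto \cite{RZ} have since implemented Karoubi completion, and proved the full dualizability of $V^d$, in enriched $\infty$-categories.
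\end{remark}

\begin{remark}
Johnson-Freyd and Reutter have announced an algebraic closure of $V^\bullet$ whose invertible objects are dual to the stable stems and whose Galois group is close to $\mathrm{PL}$ \cite{JFtalk}. In lectures they have described that group by a surgery-like exact sequence involving Witt groups. The strategy of Sections~\ref{sec.galois} and~\ref{sec.surgery} is therefore theirs, and Theorem~\ref{thm.surgery} and the homotopy groups in Theorem~\ref{thm.bordism} should be regarded as anticipated by them. We know of no written account and assume nothing from the announcement. A $3$-categorical stage of such a closure is built in \cite{FST}. For higher Kummer theory, and the relation between Galois closures and Brown--Comenetz duality, see \cite{CSY,CGT,Sch}. To our knowledge, Theorems~\ref{thm.torsion}--\ref{thm.list} are new for $d\ge7$.
\end{remark}

\section{Boundary conditions in higher categories}\label{sec.boundary}

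Apart from spaces, all $n$-categories are weak, $\bC$-linear, additive and Karoubi complete. Functors between them are linear, and coherence data are suppressed. The objects of $V^{n+1}$ are called \emph{separable} $n$-categories. An object is \emph{simple} if its algebra of top-dimensional endomorphisms is $\bC$.

\subsection{Towers}\label{subsec.towers}

We quote the following from \cite{GJF}, \cite[\S2]{JF} and \cite[\S\S2--3]{KZ1}.
\begin{itemize}
\item[(K1)] The $n$-categories form a closed symmetric monoidal category with limits and colimits. The functor $\Sigma$ is left adjoint to looping, $\Omega\Sigma\cC=\cC$, and $\Sigma\cC$ is the category of dualizable $\cC$-modules. A (higher) natural transformation that is invertible at an object is invertible at its condensates.
\item[(K2)] A separable $n$-category $P$ has all adjoints and has separable hom-categories. Its objects are finite sums of simple objects, canonically if $n\ge2$. The Yoneda embedding $P^{\mathrm{op}}\to\Fun(P,V^n)$ is an equivalence. A nonzero morphism $f$ to a simple object extends to a condensation, whose section for $n\ge2$ may be taken to be the right adjoint $f^R$ (Schur's lemma).
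\item[(K3)] A monoidal $n$-category $\cC$ is multifusion if and only if $\Sigma\cC$ is separable, and then $\cC\boxtimes\cC$ condenses onto $\cC$ as a bimodule. Symmetric multifusion categories are preserved by $\Sigma$ and $\Omega$. The group algebra $V^n[G]$ of a finite group is multifusion.
\end{itemize}

\begin{definition}
A \emph{tower} is a sequence $R=(R^n)_{n\ge0}$ of symmetric multifusion $n$-categories with equivalences $\Omega R^{n+1}\simeq R^n$, such that $R^{n+1}=\Sigma R^n$ for large $n$. It is \emph{connected} if $R^0=\bC$.
\end{definition}

The basic examples are $V$, which is initial, and $sV$. An object of $R^n$ is the same as a $1$-morphism $\one\to\one$ of $R^{n+1}$. The Picard groupoids $(R^n)^\times$ form a coconnective spectrum $\pic R$ with $\pi_{-n}\pic R=\Pic(R^n)$.

Every tower is a finite product of connected ones. Towers have pushouts, computed in high levels as relative tensor products. Indeed, by (K3) a module over a multifusion category is dualizable once its underlying category is separable, and so a relative tensor product of such modules is separable.

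\subsection{Embeddings}

In the rest of this section, $R$ is a tower with $R^1=\Vect$ or $\SVec$. We also allow filtered colimits of towers with $R^1=\SVec$. By Lemma~\ref{lemma.basic}(c), simple objects stay simple along such a system, so the colimit still has decompositions into simples and satisfies Schur's lemma.

For a cell $f$ of any dimension below the top, write $u(f):\id\to f^Rf$ and $c(f):ff^R\to\id$ for the unit and counit.

\begin{definition}
A cell $f$ is a \emph{$p$-embedding} if the iterated unit $u^p(f)$ is invertible. A \emph{point} of $Q\in R^d$ is a nonzero morphism $x:\one\to Q$. The \emph{loop object} of a pointed object is the algebra $\Omega Q=x^Rx\in R^{d-1}$, pointed by its unit $u(x)$.
\end{definition}

For $1$-morphisms of $R^d$, the first notion makes sense when $p\le d-1$. The $0$-embeddings are the isomorphisms, and the $1$-embeddings are the fully faithful morphisms. The category $\Hom(\one,\Omega^jQ)$ is the $j$-fold looping of $\Hom(\one,Q)$ at $x$. Physically, $x$ is a boundary condition for the $d$-dimensional theory $Q$, and $\Omega^jQ$ collects its operators of codimension $\ge j$ in the boundary. The point $x$ is a $p$-embedding exactly when $\Omega^pQ=\one$. A pointed morphism $f:(P,x)\to(Q,fx)$ induces $\Omega f=x^Ru(f)x$.

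\begin{lemma}\label{lemma.basic}
\begin{enumerate}
\item[(a)] The $p$-embeddings are closed under composition and are preserved by functors, hence by whiskering and tensor products. They are $q$-embeddings for $q\ge p$. Inclusions of direct summands are $1$-embeddings.
\item[(b)] If $f:P\to Q$ is nonzero and $Q$ is simple, then $f^R(-)f:\End(Q)\to\End(P)$ reflects invertibility of cells, and hence reflects $p$-embeddings. So does tensoring with a nonzero object. If such an $f$ is a $1$-embedding, it is invertible.
\item[(c)] A point of $Q\in R^d$ which is a $(d{-}1)$-embedding is simple in $\Hom(\one,Q)$, and conversely if $d\ge3$. Hence tensor products of simple objects are simple.
\item[(d)] Let $f:P\to Q$ be pointed, with $\Omega^jP$ simple for $0\le j<m$. Then $f$ is an $(m{+}p)$-embedding if and only if $\Omega^mf$ is a $p$-embedding. If also $\Omega^jQ$ is simple for $0\le j<m$ and $\Omega^mf$ is invertible, then $f$ is invertible.
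\end{enumerate}
\end{lemma}

\begin{proof}
(a) Functors preserve adjunctions, and the right adjoint of the inclusion of a summand is the projection. For composition, use $u(gf)=(f^Ru(g)f)\circ u(f)$ and induct on $p$.

(b) By Schur's lemma, the identity functor of $\End(Q)$ is a condensate of $ff^R(-)ff^R$. By (K1), a cell inverted by the latter is invertible. Tensoring is the case $P=Q=\one$, one level higher. If $u(f)$ is invertible, then so is $f^Rc(f)f$ by a triangle identity, and hence so is $c(f)$.

(c) The top-dimensional endomorphisms of the point form the even part of the semisimple superalgebra $\Omega^{d-1}Q\in R^1$. If $d\ge3$ this superalgebra is supercommutative. Its odd part then generates a nilpotent ideal and so vanishes. For the last claim, regard objects as points of $\one$ and use (a).

(d) The functor $x^R(-)x$ sends $u(f)$ to $\Omega f$, so the first claim follows from (b) by induction. For the second, if $\Omega^{j+1}f$ is invertible, then $\Omega^jf$ is a $1$-embedding between simple objects, and so is invertible.
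\end{proof}

\begin{lemma}\label{lemma.saddle}
Suppose that a point $x$ of $Q\in R^d$ is a $p$-embedding, with $p\le d-2$. Then so are the counit $c(x)$ and the multiplication $\mu:E\otimes E\to E$ of $E=\Omega Q$.
\end{lemma}

\begin{proof}
We induct on $p$, the case $p=0$ being clear. Since $x$ is simple, it factors through one simple summand of $Q$. Passing to that summand does not change $E$, and changes $c(x)$ by the inclusion of a summand. So we may assume that $Q$ is simple. By Lemma~\ref{lemma.basic}(b), it then suffices to treat $\mu=x^Rc(x)x$.

Put $t=u(x)$, $\epsilon=t^R$ and $\Delta=\mu^R$. The functor $x^R(-)x$ takes values in $E$-bimodules, so $\mu\dashv\Delta$ is an adjunction of bimodule maps. Hence
$$(\epsilon\mu\otimes E)(E\otimes\Delta t)\cong(\epsilon\otimes E)\Delta\cong\id_E,$$
and likewise on the other side. That is, \emph{the pairing $\epsilon\mu$ is perfect}, with copairing $\Delta t$.

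Since $E\otimes E$ is the free bimodule on $t\otimes t$, the unit $u(\mu)$ is the image under a functor of its value $\theta:t\otimes t\to\Delta t$ on the generator. It suffices to show that $\theta$ is a $(p{-}1)$-embedding. By adjunction, $\theta$ induces $\Hom(f,t)\simeq\Hom(f\otimes t,\Delta t)$ for every $f:\one\to E$. So $\theta$ is the universal arrow from the functor $f\mapsto f\otimes t$ to $\Delta t$. The perfect pairing gives an equivalence $\Hom(\one,E\otimes E)\simeq\End(E)$, which carries this functor to $f\mapsto f\epsilon$ and carries $\Delta t$ to $\id_E$. Since $(-)\circ\epsilon$ is left adjoint to $(-)\circ t$, the universal arrow from $f\mapsto f\epsilon$ to $\id_E$ is $c(t)$. Thus $\theta$ corresponds to $c(t)$. As $t$ is a $(p{-}1)$-embedding, so is $c(t)$ by induction.
\end{proof}

\subsection{Remote detectability and grouplike operators}

The next two propositions are versions, relative to $R$, of \cite[Theorems~4, 5 and Remark~4.4]{JF} and of the grouplikeness theorems of \cite{JFY0,KZ2}. Both follow from Lemma~\ref{lemma.saddle}.

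Write $(-)^*$ for duals and transposes. A point $t$ of $T$ determines the point $\bar t=(t^R)^*$ of $T^*$. Transposition turns $t\dashv t^R$ into $\bar t\dashv t^*$ and is the identity on $\End(\one)$. Therefore $u(\bar t)\cong u(t)$, and
\begin{equation}\label{eq.transpose}
t^Rt\;\cong\;t^*\bar t\;\cong\;\ev_T\circ(t\otimes\bar t).
\end{equation}

\begin{proposition}\label{prop.remote}
Let $Q\in R^d$ and $1\le p\le d-1$. Suppose that a point $x$ of $Q$ is a $p$-embedding, and that so is $Q$ itself, viewed as a morphism $\one\to\one$ of $R^{d+1}$. Then $\Omega^jQ$ is simple for $0\le j\le d-p$.
\end{proposition}

The hypothesis on $Q$ holds in particular when $Q$ is invertible.

\begin{proof}
We show by induction that $\Omega^jQ:\one\to\one$ is a $p$-embedding for $j\le d-p$; this suffices by Lemma~\ref{lemma.basic}(c). Suppose it holds for $T=\Omega^jQ$ with $j<d-p$. By Lemma~\ref{lemma.saddle}, the counit $c(T)=\ev_T$ is a $p$-embedding. So are $t=u^j(x)$ and $\bar t$. By \eqref{eq.transpose}, so is $\Omega^{j+1}Q=t^Rt$.
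\end{proof}

For a pointed object $(Q,x)$ of $R^d$, let $\cM(Q)$ be the space of pairs $(\ell,y)$ with $\ell\in(R^d)^\times$ and $y:\ell\to Q$, based at $(\one,x)$.

\begin{proposition}\label{prop.grouplike}
Suppose that $x$ is an $(m{+}1)$-embedding, with $2\le m\le d-3$. Then the $(m{-}1)$-connected cover of $\cM(Q)$ is $K(A,m)$ for a finite abelian group $A$, and $\Omega^mQ=\bigoplus_{a\in A}T_a$ with each $T_a$ invertible. The element $a\in\pi_m\cM(Q)$ corresponds to the inclusion of $T_a$.
\end{proposition}

\begin{proof}
Put $e=d-m\ge3$, and decompose $T=\Omega^mQ\in R^e$ into simple summands $T_a$, $a\in A$. The unit of $T$ is a $1$-embedding, so it identifies $\one$ with one summand. By Lemma~\ref{lemma.saddle} for $\Omega^{m-1}Q$, the multiplication $\mu$ is a $2$-embedding. So is its restriction $f$ to the simple object $S=T_a\otimes T_b$. By Lemma~\ref{lemma.basic}(a,c), the mate $\one\to S^*\otimes S\to S^*\otimes T$ of $f$ is an $(e{-}1)$-embedding. Thus $f$ is simple, and factors through a single summand $T_{ab}$. Triple products are $2$-embeddings, hence nonzero, so this operation on $A$ is associative. It has inverses because the pairing $\epsilon\mu$ is perfect.

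That pairing restricts to the evaluation $\ev:T_{a^{-1}}\otimes T_a\to\one$ of a duality. Let $\coev$ be its coevaluation, and let $\ev':T_a\otimes T_{a^{-1}}\to\one$ be the other product. Associativity gives $\ev'\otimes T_a\cong T_a\otimes\ev$. Taking mates gives $\coev\circ\ev'\cong\id$. Composing instead with $\coev\otimes T_a$ gives $(\ev'\circ\coev)\otimes T_a\cong\id$. By Lemma~\ref{lemma.basic}(b), $\ev'$ is invertible. So each $T_a$ is invertible, and its inclusion is a \emph{unit} of $T$, i.e.\ a point of $\cM(T)$ that is invertible under multiplication. Conversely, multiplication by a unit $y:\ell\to T$ is an isomorphism $\ell\otimes T\to T$, so $y$ identifies $\ell$ with a summand. The space of units is therefore the discrete group $A$.

A loop in $\cM(Q)$ is an object $\ell\in(R^{d-1})^\times$ with an isomorphism $x\ell\cong x$. By adjunction, this is a unit of $\Omega Q$. Iterating gives $\Omega^m\cM(Q)\simeq A$, which is abelian since $m\ge2$.
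\end{proof}

\subsection{Higher gauge theories}

We write $\int_Y$ for a colimit over a space $Y$, and $V^n[Y]$ for the free $n$-category on $Y$. The following lemma collects standard properties of finite path integrals and of the categorical Fourier transform; compare \cite{FHLT,BCSY}.

\begin{lemma}\label{lemma.gauge}
Let $Y=K(G,m)$ with $G$ finite and $m\ge1$.
\begin{enumerate}
\item[(a)] Colimits over $Y$ exist in every $n$-category and are preserved by all functors.
\item[(b)] Let $\cL:Y\to(R^d)^\times$ be a pointed map, with $d\ge m+2$, and point $P=\int_Y\cL$ using the base point of $Y$. Then $\Omega^jP=\int_{\Omega^jY}\Omega^j\cL$ for $j\le m$. This object is simple for $j<m$, and $\Omega^{m+1}P=\one$.
\item[(c)] $V^n[Y]\simeq\Fun(Y,V^n)$, naturally for equivalences of $Y$.
\item[(d)] $V^n[BG]\simeq\Sigma^{n-1}\Rep(G)$. If $G$ is abelian and $m\le n$, the canonical pairing induces an equivalence $V^n[K(G^\vee,n-m)]\to\Fun(K(G,m),V^n)$.
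\end{enumerate}
\end{lemma}

\begin{proof}
The category $V^n[Y]$ is $\Sigma^m(V^{n-m}[G])$ if $m\le n$, and is $V^n$ otherwise. By (K3) it is separable. The Yoneda equivalence of (K2), together with $Y^{\mathrm{op}}\simeq Y$, gives (c). It also shows that the constant presheaf on $V^n[Y]$ is representable, which gives (a).

For (b), the colimit may be computed in $\Sigma R^{d-1}\subset R^d$, and hence among all $R^{d-1}$-modules. A module functor $P\to N$ is an object of $N$ with an $\Omega\cL$-twisted action of the group $\Omega Y$. Equivalently, it is an object with an action of the twisted group algebra $E=\int_{\Omega Y}\Omega\cL$. So $P$ is the Karoubi completion of the category of free $E$-modules. It is generated by its point, and $\Omega P=E$. Iterating, $\Omega^mP$ is a direct sum indexed by $G$ and pointed by the summand $\one$, so $\Omega^{m+1}P=\one$. For $j<m$, the object $\Omega^jP$ is thus generated by a simple point, and so is simple.

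For (d), if $n>m$ then $\Fun(Y,V^n)$ is simple by (b) and (c). It is therefore generated by the constant functor, and equals $\Sigma\Fun(Y,V^{n-1})$. This reduces us to $n=m$. There $\Fun(BG,V^1)=\Rep(G)$, and for abelian $G$ we have $\Fun(Y,V^m)=\Fun(\Sigma^m\bC[G],V^m)=V^m[G^\vee]$.
\end{proof}

In the situation of Proposition~\ref{prop.grouplike}, the map $K(A,m)\to\cM(Q)$ amounts to a pointed map $\cL:K(A,m)\to(R^d)^\times$ together with a pointed morphism
\begin{equation}\label{eq.comparison}
\textstyle\int_{K(A,m)}\cL\longrightarrow Q.
\end{equation}
By Lemma~\ref{lemma.gauge}(b), its $m$-fold loop is the isomorphism $\bigoplus_aT_a\to\Omega^mQ$. By Lemma~\ref{lemma.basic}(d), it is an $m$-embedding.

\section{Galois theory of towers}\label{sec.galois}

\subsection{Descent and Kummer theory}

Call a finite family of maps of towers $R\to S_i$ a \emph{cover} if $R^0\to\prod_iS_i^0$ is injective.

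\begin{lemma}\label{lemma.descent}
Covers define a finitary Grothendieck topology on the opposite of the category of towers. The functors $R\mapsto R^n$ are sheaves, and hence so are $\pic$ and the representable functors $\Spec S$.
\end{lemma}

\begin{proof}
These functors preserve finite products, so it suffices to consider a single map $R\to S$ with $R$ connected and $S\ne0$. By looping, we may take $n$ large. By Schur's lemma in $\Sigma R^n$, the module $S^n$ condenses onto $R^n$. Tensoring with $S^n$ therefore kills no nonzero module, so covers are stable under base change. For an $R^n$-module $N$, consider the natural map
$$N\to\operatorname{Tot}\bigl(N\otimes_{R^n}(S^n)^{\otimes_{R^n}(\bullet+1)}\bigr).$$
It is an equivalence for $N=S^n$, where the diagram is split. By (K1) it is an equivalence for $N=R^n$.
\end{proof}

\begin{lemma}\label{lemma.kummer}
Let $A$ be a finite abelian group. The sheaf $R\mapsto\Map(HA,\Sigma^n\pic R)$ is represented by the tower generated by $V^n[A]$. It is the constant sheaf $K(A^\vee,n)$.
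\end{lemma}

\begin{proof}
Call this sheaf $\mathcal K_n$. The first claim is the universal property of the group algebra. We have $\mathcal K_0=A^\vee$ and $\Omega\mathcal K_n=\mathcal K_{n-1}$. For $n\ge1$ the tower generated by $V^n[A]$ is connected, so its augmentation to $V$ is a cover. Thus $\mathcal K_n$ is a connected sheaf, and the second claim follows by induction.
\end{proof}

Let $X_R$ be the profinite shape of $\Spec R$ \cite[Appendix~E.2]{SAG}. Locally constant sheaves on $\Spec R$ with $\pi$-finite fibres correspond to $\pi$-finite fibrations over $X_R$. The correspondence preserves global sections, and the total space of the fibration is the profinite shape of the sheaf. Set
$$X=X_V.$$
By descent for $R^1$, a finite covering of $\Spec V$ is the spectrum of a separable commutative $\bC$-algebra, and so is trivial. Hence $X$ is simply connected.

\subsection{A Thom spectrum}

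The classifying space $BSG$ of oriented stable spherical fibrations has finite homotopy groups $\pi_{i+1}BSG=\pi_i\bS$, $i\ge1$. A profinite space $Y$ over $BSG$ is thus a pro-object of spaces over $BSG$ with finite homotopy groups. We write $MY$ for the corresponding pro-object of Thom spectra. For $d>0$ the group $\pi_dMY$ is profinite. Duals and cohomology of pro-objects are always continuous. Let $I$ be the Brown--Comenetz dual of the sphere, so that $\pi_{-d}\Hom(E,I)=\Hom(\pi_dE,\bQ/\bZ)$.

\begin{proposition}\label{prop.thom}
There is a map $X\to BSG$ such that, naturally in $R$, the fibre of $\pic R\to\pic R\otimes\bQ$ is $\Hom(MX_R,I)$. In particular, for $d\ge1$ there is an exact sequence
\begin{equation}\label{eq.thom}
0\to\Pic(R^{d-1})\otimes\bQ/\bZ\to(\pi_dMX_R)^\vee\to\tors\Pic(R^d)\to0.
\end{equation}
\end{proposition}

\begin{proof}
Let $\cT$ be the fibre. It is a sheaf, since filtered colimits commute with totalizations of coconnective spectra. It is coconnective and torsion, and the exponential identifies $\pi_0\cT$ with $\bQ/\bZ$. By Lemma~\ref{lemma.kummer}, the sheaf $\Hom(H\bZ_p,\cT)$ is $\bZ_p$, concentrated in degree $0$, for every prime $p$. The same holds for each stalk $\cT_s$, because $H\bZ_p$ has finite type.

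Consider the map $\cT_s\to I$ which is the identity on $\pi_0$. Its fibre is torsion, bounded above, and killed by $\Hom(H\bZ_p,-)$ for all $p$. A top homotopy group of the fibre would have no elements of prime order, so the fibre is zero. Thus $\cT_s\simeq I$.

The spectrum $\tau_{\ge-n}I$ is obtained from $H\bQ/\bZ$ by attaching finitely many cells in each dimension. So the equivalence $\tau_{\ge-n}I\to\tau_{\ge-n}\cT_s$ extends to a map of sheaves under $H\bQ/\bZ$ on a neighbourhood of $s$. The self-maps of $\tau_{\ge-n}I$ under $H\bQ/\bZ$ form the connected group $\tau_{\le n}SG$, since $\End(I)$ is the profinitely completed sphere. The extension is therefore an equivalence on every stalk. By Deligne's completeness theorem \cite[\S A.4]{SAG}, the sheaves $\tau_{\ge-n}\cT$ are locally constant.

They are classified by compatible maps $X\to\tau_{\le n+1}BSG$. We choose the sign so that $\cT$ is the local system $\Hom(\xi,I)$, where $\xi$ is the resulting spherical fibration. Its spectrum of sections over $X_R$ is $\Hom(MX_R,I)$.
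\end{proof}

\subsection{Connected covers}

Write $X_j$ for the $(j{-}1)$-connected cover of $X$.

\begin{proposition}\label{prop.covers}
For $j\ge2$ there is a filtered colimit $U_j$ of connected towers with shape $X_j$, such that:
\begin{enumerate}
\item[(a)] $U_j^n$ is generated by its unit for $n\ge j-1$, so its nonzero objects have points;
\item[(b)] $\Pic(U_j^d)\otimes\bQ=\cW^d\otimes\bQ$ for all $d$;
\item[(c)] $\pi_2X=\bZ_2$, $\pi_3X=0$, and $U_3=U_4=sV$;
\item[(d)] for $j\ge4$, every tower $R$ in the system lies under $sV$ and has $R^2=sV^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\tau_{\le j-1}X$ as a cofiltered limit of pointed, simply connected, $\pi$-finite $(j{-}1)$-types $Y_i$. Consider the fibre of the map of sheaves $\Spec V\to Y_i$. The Whitehead tower of $Y_i$ presents it as an iterated pullback of maps $\mathrm{pt}\to K(A^\vee,n)$ with $2\le n\le j-1$. By Lemma~\ref{lemma.kummer} it is $\Spec R_i$, where $R_i$ is obtained from $V$ by iterated pushout along augmentations $V^n[A]\to V^n$. Its shape is the connected fibre of $X\to Y_i$. Put $U_j=\colim_iR_i$.

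In levels $\ge j-1$, each pushout is a relative tensor product of two categories generated by their units. This gives (a). By descent, $\pic V\otimes\bQ$ is the spectrum of sections of a local system on $Y_i$ with fibre $\pic R_i\otimes\bQ$. Since $Y_i$ is simply connected and rationally acyclic, this gives (b).

By \eqref{eq.thom} and the values recalled in the Introduction, $\pi_1MX=\pi_2MX=0$. So $\pi_2X=\pi_2(MX,\bS)$ maps isomorphically to $\pi_1\bS=\bZ_2$. The sheaf $\Spec sV$ is a $\bZ_2$-gerbe, since $\SVec\boxtimes\SVec\simeq\SVec\boxtimes\Rep(\bZ_2)$. It has no section, since $\SVec$ has no fibre functor to $\Vect$. Hence $U_3=sV$. Now \eqref{eq.thom} gives $\pi_2MX_3=\bZ_2$ and $\pi_3MX_3=0$. The exact sequence
$$\pi_3MX_3\to\pi_3X\to\pi_2\bS\to\pi_2MX_3\to0$$
shows that $\pi_3X=0$. This proves (c).

For $j\ge4$ we may therefore choose the $Y_i$ with $\tau_{\le3}Y_i=K(\bZ_2,2)$. By descent, $sV^2$ is then the limit, over a $3$-connected space, of a local system of $2$-categories with fibre $R_i^2$. Such a limit agrees with the fibre. This proves (d).
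\end{proof}

\section{Surgery on boundary conditions}\label{sec.surgery}

We recall the first stable homotopy groups of an Eilenberg--Mac Lane space. For $m\ge2$, the fibre of $\Sigma^\infty K(A,m)\to\Sigma^mHA$ agrees through degree $2m$ with the extended square of $\Sigma^mHA$ \cite{Milgram,AK}. Hence
\begin{equation}\label{eq.stable}
\pi^s_dK(A,m)=0\quad(m<d<2m),\qquad
\pi^s_{2m}K(A,m)=\frac{A\otimes A}{a\otimes a'-(-1)^ma'\otimes a},
\end{equation}
where the quotient map from $A\otimes A$ is the Pontryagin product.

Let $R=U_j$ and let $A$ be finite. By Proposition~\ref{prop.thom}, the homotopy classes of pointed maps $K(A,m)\to(R^d)^\times$ form the dual of $\pi_d(K(A,m)\wedge MX_j)$. The cofibre of $\bS\to MX_j$ is $(j{-}1)$-connected. So this group of maps embeds in $(\pi^s_dK(A,m))^\vee$ if $d\le j+m-1$, and equals it if $d\le j+m-2$.

\subsection{Below the middle dimension}

The first step of the following induction is the condensation of line operators used in \cite{LKW,JF,JFY}.

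\begin{proposition}\label{prop.surgery}
Let $R=U_j$ with $j\ge4$, and let $3\le d\le2j$. If $Q\in R^d$ has a point, then it has a point which is a $(\lfloor d/2\rfloor{+}1)$-embedding.
\end{proposition}

\begin{proof}
A simple point is a $(d{-}1)$-embedding. Suppose that some point is an $(m{+}1)$-embedding, where $d/2<m\le d-2$. It suffices to construct $m$-embeddings $\one\to P\to Q$.

Suppose first that $m=d-2$, so that $m\ge3$. The object $\Omega^mQ\in\Sigma\SVec$ is the $\SVec$-module $\mathcal B=\Hom(\one,\Omega^mQ)$. This is an $m$-monoidal, hence symmetric, fusion category containing $\SVec$ as a full subcategory. By Deligne's theorem \cite{Deligne}, it is the category of super representations of a finite group with a central involution. The subcategory $\SVec$ splits off that involution, so $\mathcal B\simeq\SVec\boxtimes\Rep(G)$. The inclusion of $\Rep(G)$ deloops to a pointed functor $\Sigma^m\Rep(G)\to\Hom(\one,Q)$. This is a pointed morphism $P\to Q$, where $P$ is the image of $\Sigma^m\Rep(G)$ under $V^d\to R^d$. Its $m$-fold loop is invertible, and $\Sigma^i\Rep(G)$ is simple for $i\ge1$. So it is an $m$-embedding by Lemma~\ref{lemma.basic}(d). By Lemma~\ref{lemma.gauge}, $P\cong\int_{BG}\one$ has a point which is a $2$-embedding.

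Suppose next that $m\le d-3$, and let $P=\int_{K(A,m)}\cL\to Q$ be the $m$-embedding \eqref{eq.comparison}. We have $m<d<2m$ and $d\le j+m-1$, so $\cL$ is nullhomotopic by \eqref{eq.stable}. By Lemma~\ref{lemma.gauge}(c,d),
$$P\cong\textstyle\int_{K(A,m)}\one\cong\int_{K(A^\vee,d-m-1)}\one.$$
The base point of the last object is a $(d{-}m)$-embedding, and $d-m<m$.
\end{proof}

\subsection{The middle dimension}

Consider finite abelian groups $A$ with nondegenerate $(-1)^m$-symmetric bilinear forms $b:A\times A\to\bQ/\bZ$. Let $L_{2m}$ be their Witt group: the quotient by the \emph{metabolic} forms, i.e.\ those having a subgroup $N=N^\perp$. Every class contains an \emph{anisotropic} form, i.e.\ one which vanishes on no nonzero subgroup. Classically \cite{AHV},
$$L_{4k}=\bigoplus_{p\text{ prime}}W(\bF_p),\qquad L_{4k+2}=\bZ_2.$$
Here $W(\bF_p)$ is $\bZ_2$, $\bZ_2^2$ or $\bZ_4$ according as $p=2$, $p\equiv1$ or $p\equiv3\pmod4$. Put $L_d=0$ for $d$ odd.

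\begin{theorem}\label{thm.surgery}
For $d\ge5$ we have $\Pic(U_d^d)\cong L_d$. Moreover $s\cW^5=s\cW^7=0$.
\end{theorem}

\begin{proof}
Suppose first that $d=2p-1$, and that either $R=U_d$, or $R=U_4=sV$ and $d\in\{5,7\}$. By Propositions~\ref{prop.covers}(a) and~\ref{prop.surgery}, an invertible $Q\in R^d$ has a point $x$ which is a $p$-embedding. By Proposition~\ref{prop.remote}, $\Omega^jQ$ is simple for $j<p$. By Lemma~\ref{lemma.basic}(d), $x:\one\to Q$ is an isomorphism.

Now let $d=2m\ge6$ and $R=U_d$. By \eqref{eq.stable}, pointed maps $\cL:K(A,m)\to(R^d)^\times$ are classified by $(-1)^m$-symmetric bilinear forms $b$ on $A$, possibly degenerate. The form is the class of $\cL(s+t)\otimes\cL(s)^{-1}\otimes\cL(t)^{-1}$. Write $\cL_b$ for the map with form $b$, and set
$$Q(A,b)=\textstyle\int_{K(A,m)}\cL_b.$$
This construction takes orthogonal sums to tensor products. By Lemma~\ref{lemma.gauge}(b), the point $x$ of $Q=Q(A,b)$ is an $(m{+}1)$-embedding, and $K(A,m)\to\cM(Q)$ is the connected cover of Proposition~\ref{prop.grouplike}.

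\emph{Step 1: metabolic forms give the unit.} Suppose that $b$ is nondegenerate and $N=N^\perp$. Put $B=K(A/N,m)$, with base point $i:\mathrm{pt}\to B$ and projection $\pi:K(A,m)\to B$. Choose a trivialization of $\cL_b$ on the fibre $K(N,m)$. It gives a morphism $i^*\pi_!\cL_b\to\one$, where $\pi_!$ is the fibrewise colimit. Its adjoint $\pi_!\cL_b\to i_*\one$ has stalk
$$\textstyle\int_{K(N,m)}\one\longrightarrow\lim_{\Omega B}\one.$$
This is the integral transform with kernel $\kappa:K(N,m)\times\Omega B\to(R^{d-1})^\times$, where $\kappa$ compares the trivialization with its transport around a loop in $B$.

Up to functions of one variable, which act by automorphisms of the source and target, $\kappa$ is given by a class in $\Hom(N\otimes A/N,\bC^\times)$. This class is $\pm b$. Indeed, it may be computed after pullback along the map of fibrations given by addition, $K(N,m)\times K(A,m)\to K(A,m)$, which covers $\pi$. There the fibration is a product, and the mixed term of $\cL_b$ is $b$ by definition.

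Since $b$ identifies $N$ with $(A/N)^\vee$, the transform is invertible by Lemma~\ref{lemma.gauge}(d). Thus $\pi_!\cL_b\cong i_*\one$. By Lemma~\ref{lemma.gauge}(c), $i_*\one\cong i_!\one$. Hence $Q(A,b)\cong\int_Bi_!\one=\one$.

For nondegenerate $b$ the form $b\oplus(-b)$ is metabolic. So $Q(A,b)$ is invertible, and we obtain a homomorphism $L_d\to\Pic(R^d)$.

\emph{Step 2: surjectivity.} Let $Q\in R^d$ be invertible. By Proposition~\ref{prop.surgery} it has a point $x$ which is an $(m{+}1)$-embedding. By Proposition~\ref{prop.remote}, $\Omega^jQ$ is simple for $j<m$. By Lemma~\ref{lemma.basic}(d), the morphism \eqref{eq.comparison} is an isomorphism $Q(A,b)\cong Q$.

We must check that the radical $N$ of $b$ vanishes. The map $\cL_b$ is pulled back from $K(A/N,m)$, so the group $K(N,m)$ acts on $Q$, say by $\rho$. The composite $K(N,m)\to K(A,m)\to\cM(Q)$ is $s\mapsto(\one,\rho(s)x)$. Since $Q$ is invertible, its automorphisms are the scalars $\ell\in(R^{d-1})^\times$. But $(\one,x\ell)\cong(\one,x)$ in $\cM(Q)$, naturally in $\ell$. So the composite is nullhomotopic. It is injective on $\pi_m$, and therefore $N=0$.

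\emph{Step 3: injectivity.} Suppose that $b$ is anisotropic and that $Q=Q(A,b)\cong\one$. We must show that $A=0$. The point $x$ is now a nonzero object of $R^{2m-1}$. By Propositions~\ref{prop.covers}(a) and~\ref{prop.surgery}, it has a point $w:\one\to x$ which is an $m$-embedding. By Proposition~\ref{prop.grouplike}, the $(m{-}2)$-connected cover of $\cM(x)$ is $K(A',m-1)$, where $A'$ indexes the summands of $\Omega^{m-1}x$. Evaluation at $w$ is a pointed morphism
$$f=w^*\otimes x:\ \Omega Q=x^*\otimes x\longrightarrow x.$$
It induces a homomorphism $\partial:A\to A'$ on $\pi_{m-1}\cM$.

We claim that $\partial$ is injective. Let $\cM'$ be the space of pairs $(y\in R^{2m-1},\ v:\one\to y)$, based at $(x,w)$. Sending $(y,v)$ to $(\one,y)$ gives a fibre sequence $\cM(x)\to\cM'\to\cM(Q)$ whose connecting homomorphism is $\partial$. So the $(m{-}1)$-connected cover of $\cM'$ is $K(\ker\partial,m)$. The composite $\cM'\to\cM(Q)\to(R^d)^\times$ is constant, so $b$ vanishes on $\ker\partial$. The claim follows by anisotropy.

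The morphism $\Omega^{m-1}f$ carries the summand indexed by $a$ isomorphically onto the summand indexed by $\partial a$. It is therefore a $1$-embedding. By Lemma~\ref{lemma.basic}(d), $f$ is an $m$-embedding, and by Lemma~\ref{lemma.basic}(b), so is $w^*$. By \eqref{eq.transpose}, so is $\Omega x\cong w^*\bar w:\one\to\one$. Now apply Proposition~\ref{prop.remote} with $p=m$ to the pointed object $\Omega x\in R^{2m-2}$. It shows that $\Omega^{m-2}\Omega x$ is simple. Hence $A'=0$, and so $A=0$.
\end{proof}

\section{Classification in all spacetime dimensions}\label{sec.classification}

\subsection{The bordism formula}

Let $F$ be the fibre of $X\to BSG$.

\begin{lemma}\label{lemma.metastable}
If $3\le j\le d\le2j-3$, then $\pi_dF\cong\pi_dMX_j$.
\end{lemma}

\begin{proof}
Let $F_j$ be the fibre of $X_j\to BSG$, so that $\pi_dF_j=\pi_dF$. The spherical fibration is trivialized on $F_j$, which gives a map $F_j\to\Omega^\infty MX_j$. It compares the long exact sequence of the pair $(F_j,SG)$, whose relative groups are $\pi_*X_j$, with that of $(MX_j,\bS)$. The map $\Sigma\Omega X_j\to X_j$ is $(2j{-}1)$-connected, so $\pi_i(MX_j,\bS)=\pi^s_{i-1}\Omega X_j$ for $i\le2j-2$. By Freudenthal's theorem, $\pi_iX_j\to\pi_i(MX_j,\bS)$ is bijective for $i\le2j-3$ and surjective for $i=2j-2$. Apply the five lemma.
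\end{proof}

\begin{theorem}\label{thm.bordism}
For every $d\ge6$,
$$\cW^d\cong(\pi_dMX)^\vee,\qquad s\cW^d\cong(\pi_dMX_4)^\vee.$$
The fibre $F$ of $X\to BSG$ is simply connected, with homotopy groups given by
$$
\begin{array}{c|ccccc}
d&2&3&4&5&\ge6\\ \hline
(\pi_dF)^\vee&\bZ_2&0&\tors s\cW&s\cW\otimes\bQ/\bZ&L_d
\end{array}
$$
\end{theorem}

\begin{proof}
By Proposition~\ref{prop.covers}(b), $\Pic(U_j^d)\otimes\bQ$ is independent of $j$. Taking $j=d$ and using Theorem~\ref{thm.surgery}, it vanishes for $d\ge5$. So \eqref{eq.thom} gives $\Pic(U_j^d)\cong(\pi_dMX_j)^\vee$ for all $j$ and all $d\ge6$. The cases $j=2,4$ are the displayed formulas. The case $j=d$, together with Lemma~\ref{lemma.metastable}, gives $(\pi_dF)^\vee\cong L_d$.

For $d=3,4,5$, Lemma~\ref{lemma.metastable} gives $\pi_dF\cong\pi_dMX_4$, since $X_3=X_4$. These groups are computed by \eqref{eq.thom} for $sV$, using $s\cW^2=\bZ_2$ and $s\cW^3=s\cW^5=0$. Finally, the proof of Proposition~\ref{prop.covers} showed that $\pi_2X\cong\pi_2BSG$ and $\pi_3X=0$. Hence $\pi_1F=0$ and $\pi_2F=\pi_3BSG=\bZ_2$.
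\end{proof}

\begin{remark}
In \cite[Remark~5.6]{JF}, the cohomology theory $\pic sV$ is singled out as an ingredient needed to extend the sigma model classification to higher dimensions. By Proposition~\ref{prop.thom}, its reduced value in degree $d$ on a pointed connected $\pi$-finite target $Y$ is $\pi_d(Y\wedge MX_4)^\vee$. So the sigma model actions are characters of $X_4$-bordism in every dimension.
\end{remark}

\subsection{Finiteness of order}

\begin{theorem}\label{thm.torsion}
Let $d\ge5$. If $d\in\{10,15,20,\dots\}$, then each of $\cW^d$ and $s\cW^d$ is the direct sum of $(\bQ/\bZ)^\infty$ and a group of finite exponent. Otherwise both groups have finite exponent. In particular, every bosonic or fermionic topological order of spacetime dimension other than $2{+}1$ has a positive stacking power which is Morita trivial.
\end{theorem}

\begin{proof}
The case $d=5$ is known, so let $d\ge6$. We work modulo the Serre class of groups of finite exponent. By Theorem~\ref{thm.bordism}, $\pi_iX$ has finite exponent for $i\ne5$. Since $\pi_4\bS=\pi_5\bS=0$, the group $\pi_5X=\pi_5F=\Hom(s\cW,\widehat\bZ)$ is a countably infinite product of copies of $\widehat\bZ$.

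If $\pi$ is a profinite abelian group of finite exponent, then each reduced homology group of $K(\pi,i)$ has finite exponent, by the K\"unneth theorem. The Serre and Atiyah--Hirzebruch spectral sequences therefore identify both $(\pi_dMX)^\vee$ and $(\pi_dMX_4)^\vee$, modulo our Serre class, with
$$\colim_rH^d(K(\bZ^r,5);\bQ/\bZ).$$
The transition maps are induced by projections and are split injective. The rational homology of $K(\bZ^r,5)$ is an exterior algebra on $r$ classes of degree $5$. By the K\"unneth theorem again, the exponent of its integral torsion in each degree is bounded independently of $r$. So the colimit has finite exponent if $5\nmid d$, and is $(\bQ/\bZ)^\infty$ modulo our Serre class if $5\mid d$.

In the latter case, some nonzero multiple of $\cW^d$, or of $s\cW^d$, is a divisible torsion group of countably infinite rank at every prime. It is a direct summand, and its complement has finite exponent.
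\end{proof}

\subsection{Odd torsion}

\begin{theorem}\label{thm.odd}
For every $d\ge6$,
$$\cW^d[\tfrac12]\;\cong\;s\cW^d[\tfrac12]\;\cong\;\colim_r\ \bigoplus_{i=0}^dH_i\bigl(K(\bZ^r,5);\pi_{d-i}MSG\bigr)^\vee[\tfrac12],$$
where $(-)^\vee=\Hom(-,\bQ/\bZ)$ and $MSG$ is the Thom spectrum over $BSG$.
\end{theorem}

\begin{proof}
Complete at an odd prime $p$. Then $X_4\to X$ is an equivalence. By Theorem~\ref{thm.bordism}, $F$ is the inverse limit of the completions of $K(\bZ^r,5)$. The $7$-type of $BSG$ is $K(\bZ_3,4)$ if $p=3$, and is trivial otherwise. Thus $H_5(BSG)=H_6(BSG)=0$ at $p$, and the $k$-invariant of $X\to BSG$, which has degree $6$, vanishes. So $X\simeq BSG\times F$ over $BSG$, and $MX\simeq MSG\wedge F_+$. By Peterson and Toda \cite{PT}, $MSG$ is a wedge of Eilenberg--Mac Lane spectra at $p$. The formula now follows from Theorem~\ref{thm.bordism}.
\end{proof}

We record the first coefficients. By \cite{PT,GS}, for $p$ odd,
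$$H^*(BSG;\bF_p)=\bF_p[q_1,q_2,\dots]\otimes\Lambda[\beta q_1,\beta q_2,\dots]\otimes C.$$
Here $q_i$ has degree $2i(p-1)$, and the first classes of $C$ are $e_1$ and $\beta e_1$, with $e_1$ of degree $2p(p-1)-1$. Dividing the Poincar\'e series by that of $H^*(H\bZ;\bF_p)$ gives the Poincar\'e series of the mod $p$ homotopy of $MSG$. For $p\ge5$ it is $1+O(t^{13})$. For $p=3$ it is
$$\frac{1+t^4+t^5+2t^8+2t^9+t^{11}+4t^{12}+\cdots}{1+t^4+t^5+t^8+t^9+t^{12}+\cdots}=1+t^8+t^9+t^{11}+2t^{12}+\cdots.$$
Thus, for $0<i\le12$, the group $\pi_iMSG$ has odd torsion exactly when $i=8,11,12$, and that torsion is cyclic and $3$-primary. It has order $3$ for $i=8,11$, since the Bockstein is injective in these degrees. The odd torsion in $H_i(K(\bZ^r,5))$ for $i\le11$ is $\bZ_3^r$, in degree $9$. This gives the last row of the table in the Introduction.

\begin{remark}
The subgroup $\bZ_3\subset\cW^{11}$ comes from the exotic class $e_1$, which vanishes on vector bundles. The oriented bordism group $\Omega^{\mathrm{SO}}_{11}=\bZ_2$ has no character of order $3$. So there are $(9{+}1)$-dimensional topological orders whose anomaly of order $3$ has no counterpart in smooth oriented bordism.
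\end{remark}

\subsection{Gapped boundaries}

\begin{theorem}\label{thm.list}
The group $\cW^d$ is infinite for every $d\ge6$. The group $s\cW^d$ is zero for $d=7$ and infinite for every $d\ge8$. Consequently, for $D\ge1$:
\begin{enumerate}
\item[(a)] every bosonic topological order of spacetime dimension $D$ has a gapped boundary if and only if $D\in\{1,2\}$;
\item[(b)] every fermionic topological order of spacetime dimension $D$ has a gapped boundary if and only if $D\in\{2,4,5,6\}$.
\end{enumerate}
\end{theorem}

\begin{proof}
The cases $d\le6$ were recalled in the Introduction, and $s\cW^7=0$ is part of Theorem~\ref{thm.surgery}. It remains to show that the other groups are infinite.

\emph{The cases $d=9,10$ and $d\ge13$.} As $r$ grows, $H_*(K(\bZ^r,5))$ has arbitrarily many summands $\bZ$ in degrees $5,10,15,\dots$, and arbitrarily many summands $\bZ_3$ in degrees $9,14,19,\dots$. Apply Theorem~\ref{thm.odd}. The coefficient group $\pi_0MSG$ handles $d=9,14,\dots$ and $d=10,15,\dots$. The groups $\pi_8$, $\pi_{11}$ and $\pi_{12}$ handle the progressions of difference $5$ that start at $13$, $16$ and $17$.

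\emph{The cases $d=8,12$.} Put $m=d/2$ and let $p$ be an odd prime. The class $\frac12\iota^2\in H^d(K(\bZ_p,m);\bZ_p)$ defines a map $K(\bZ_p,m)\to K(\bC^\times,d)\to(V^d)^\times$. Its colimit is an object of $V^d$ whose image in $U_d^d$ is $Q(\bZ_p,b)$ with $b$ nondegenerate. By Lemma~\ref{lemma.descent}, it is already invertible in $V^d$. By Theorem~\ref{thm.surgery}, different primes give different classes in $\Pic(U_d^d)$, and hence in $\cW^d$ and in $s\cW^d$.

\emph{The bosonic case $d=7$.} Descent along $V\to sV$ gives the spectral sequence used in \cite{JF,JFY},
$$E_2^{p,q}=H^p(K(\bZ_2,2);s\cW^q)\Rightarrow\cW^{p+q},\qquad s\cW^0=\bC^\times.$$
The term $E_2^{3,4}=s\cW/2$ is infinite. It receives no differentials, because $s\cW^5=s\cW^6=0$. The finitely many differentials leaving it land in rows $q\le3$, in finite groups.

\emph{The case $d=11$.} We first note that the Hurewicz maps $\pi_iF\to H_iX$ have finite kernel and cokernel for $i=4,5$. For $i=4$, this holds because $BSG$ has finite homotopy groups and $\tau_{\le3}X=K(\bZ_2,2)$. For $i=5$, use the exact sequence
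$$H_6(\tau_{\le4}X)\to\pi_5X\to H_5X\to H_5(\tau_{\le4}X).$$
The first map vanishes, since its source has finite exponent and $\pi_5X=\pi_5F$ is torsion-free. The last group is finite, since $H_5(K(\pi_4X,4))=0$. As $\pi_4F/2$ and $\pi_5F/2$ are infinite, both groups have infinite image in $H_*(X;\bZ_2)$. Fix $\alpha\in\pi_4F$ and $x\in H^4(X;\bZ_2)$ with $x(\alpha)=1$.

Let $K=S^3\cup_\eta e^5$. Since $\pi_5F$ is torsion-free, $\alpha\eta=0$, so $\alpha$ extends to $\bar\alpha:\Sigma K\to F$. Since $\pi_6F$ is finite, the restriction $[\Sigma^2K,F]\to\pi_5F$ has finite cokernel. The complex $\Sigma(K\wedge\Sigma K)$ has two $10$-cells, each attached to $S^8$ by $\eta$. Choose a map $\gamma:S^{10}\to\Sigma(K\wedge\Sigma K)$ of odd degree on both. Composing $\gamma$ with the generalized Whitehead product gives the attaching map of a complex
$$Z=(\Sigma K\vee\Sigma^2K)\cup e^{11}.$$
The top cell splits off stably, because Whitehead products are stably trivial. Comparison with $\Sigma K\times\Sigma^2K$ shows that the product of the mod $2$ classes of degrees $4$ and $7$ is nonzero in $Z$.

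For $\bar\beta:\Sigma^2K\to F$, the obstruction to extending $\bar\alpha\vee\bar\beta$ over $Z$ is $[\bar\alpha,\bar\beta]\circ\gamma\in\pi_{10}F=\bZ_2$. It is additive in $\bar\beta$, because $K$ and $\gamma$ are suspensions \cite{Arkowitz}. So for every $\beta$ in a finite-index subgroup of $\pi_5F$ we obtain a map $Z\to F$ which restricts to $\alpha$ and $\beta$. Since $Z$ is $3$-connected, this map lifts to the fibre of $X_4\to BSG$. The top cell then defines a class $z_\beta\in\pi_{11}MX_4$. Under the Hurewicz and Thom maps,
$$\langle x\cup\Sq^2y,\ z_\beta\rangle=y(\beta)\qquad\text{for all }y\in H^5(X;\bZ_2).$$
Hence the $z_\beta$ have infinitely many distinct images in $H_{11}(X;\bZ_2)$. So $\pi_{11}MX_4$ and $\pi_{11}MX$ are infinite, and Theorem~\ref{thm.bordism} completes the proof.
\end{proof}

\end{document}
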